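\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[A Hurwitz inequality for Fano targets]{A Hurwitz inequality for finite morphisms onto Fano manifolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
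Let $f:Y\to X$ be a finite surjective morphism of smooth projective $n$-folds, where $X\not\cong\PP^n$ is Fano of Picard number $1$, and let $A$ be very ample on $Y$. We prove that $-f^*K_X-6\ell(K_Y+(n+1)A)$ is never ample, where $\ell\le n$ is the least anticanonical degree of a free rational curve on $X$. This is optimal in every dimension up to the value of the absolute constant $6$, and it gives an explicit form of Amerik's boundedness conjecture. We also prove boundedness for arbitrary normal sources of Picard number $1$, and an explicit bound for morphisms onto singular quadrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are complex. Let $f:Y\to X$ be a finite surjective morphism of smooth projective varieties. If $K_X$ is ample, then the Hurwitz inequality $f^*K_X\le K_Y$ controls $f$ in terms of its source. If $X$ is Fano, that inequality gives no upper bound, and the power maps of $\PP^n$ show that an exception has to be made. Amerik predicted that there is no other exception when the second Betti number is $1$.

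\begin{conjecture}[{\cite{Ame97}; see \cite[Conjecture 1.1]{SZ22}}]\label{conj}
Fix smooth projective varieties $X\not\cong\PP^n$ and $Y$ of dimension $n\ge2$ with $b_2=1$. Then the discrete invariants of $X$ and $Y$ bound the degree of every finite morphism $Y\to X$.
\end{conjecture}

The conjecture has been studied for threefolds (\cite{Ame97}, \cite{ARV99}), for smooth quadrics (\cite{Ame07}), and for Fano sources when $X$ has a rational curve with trivial normal bundle (\cite{HM03}). Shao and Zhong \cite[Theorem 1.5]{SZ22} proved boundedness when $X$ and $Y$ are Fano fourfolds and $X$ has index $>1$. Kawakami and Totaro \cite[Theorem B and Proposition 2.7]{KT23} showed that unbounded degrees force Bott vanishing on $X$. This removed the Fano condition on $Y$ and also covered hypersurfaces. Wang \cite{Wan26} checked that Bott vanishing fails for the known Fano fourfolds of Picard number $1$ and index $1$.

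These results concern particular classes of targets. We treat all targets at once, and our main interest is the following finer problem.

\begin{question}\label{ques}
What replaces the Hurwitz inequality when $X\not\cong\PP^n$ is a Fano manifold of Picard number $1$? Does boundedness persist when $Y$ is singular?
\end{question}

Write $\ell(X)$ for the least anticanonical degree of a free rational curve on $X$. By \cite{CMS02}, we have $\ell(X)\le n$ unless $X\cong\PP^n$. Our first result answers the first half of Question \ref{ques}.

\begin{theorem}\label{thm-main}
Let $X\not\cong\PP^n$ be a Fano manifold of dimension $n$ and of Picard number $1$. Let $f:Y\to X$ be a finite surjective morphism from a smooth projective variety, and let $A$ be a very ample divisor on $Y$. Then
\[
-f^*K_X-6\,\ell(X)\bigl(K_Y+(n+1)A\bigr)
\]
is not ample. In particular, if $\rho(Y)=1$, then
\[
\deg(f)\cdot(-K_X)^n\le(6n)^n\bigl(K_Y+(n+1)A\bigr)^n.
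\]
\end{theorem}

For instance, suppose that $X$ is covered by lines with respect to its fundamental divisor $H$, and that $f^*H\equiv mA$ and $K_Y\equiv\kappa A$. Then the theorem reads
\[
m\le 6(\kappa+n+1).
\]
In each dimension $n\ge3$ there are examples with $\kappa+n+1=2m-1$ for every $m\ge1$ (Example \ref{ex-fermat}). Thus the inequality is optimal up to an absolute constant. For $Y=\PP^n$ it recovers Lazarsfeld's theorem \cite{Laz84}.

\begin{corollary}\label{cor}
Conjecture \ref{conj} holds. If $X$ is Fano and $H_Y$ is any ample divisor on $Y$, then one has the explicit bound
\[
\deg(f)\cdot(-K_X)^n\le\bigl(6n(n+2)^2\bigr)^n\Bigl(K_Y+\tbinom{n+1}{2}H_Y\Bigr)^n.
\]
\end{corollary}

Next we drop the smoothness of the source. No condition other than normality is imposed on its singularities.

\begin{theorem}\label{thm-normal}
Let $X\not\cong\PP^n$ be a Fano manifold of dimension $n$ and of Picard number $1$. There is a constant $c(X)$ with the following property. For every normal projective variety $Y$, every very ample divisor $A$ on $Y$ of degree $d=A^n$, and every finite surjective morphism $f:Y\to X$, the divisor $-f^*K_X-c(X)(d-1)A$ is not ample. In particular, $\deg(f)\le c(X)^nd^{\,n+1}$ if $\rho(Y)=1$.
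\end{theorem}

Shao and Zhong also raised the boundedness problem for singular quadrics, and they settled the case of endomorphisms in \cite[Theorem 1.7]{SZ22}. We obtain an explicit bound for exactly those quadrics which, by their theorem, have no non-isomorphic surjective endomorphism.

\begin{theorem}\label{thm-quadric}
Let $X\subseteq\PP^{n+1}$ be defined by a quadratic form of rank at least $5$. Let $Y$ be a normal projective variety with a very ample divisor $A$ of degree $d$. If $f:Y\to X$ is finite and surjective with $f^*\OO_X(1)\equiv mA$, then $m\le2(d-1)$.
\end{theorem}

Let us describe the proof of Theorem \ref{thm-main} and its debts to earlier work. Suppose that the divisor in the theorem is ample. As in \cite{KT23} and its logarithmic version \cite{Tot23}, we use the trace of differential forms to transfer positivity from $Y$ to $X$.

In Section \ref{sec-cones} we do this on cones of minimal rational curves, and find that the curves through a general point are parametrized by linear spaces. Fang and Sun \cite{FS26} use the same ruled surfaces to obtain linearity from a different hypothesis, the Frobenius semipositivity of $T_X$.

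In Section \ref{sec-ram} we study the divisor $D$ covered by non-free rational curves of small degree. The idea that such a divisor forces ramification goes back to \cite{Ame97} (see also \cite[Section 8]{SZ22}), and it is related to the discriminants of \cite{HM03} and \cite{HN11}. We estimate this ramification and deduce that $D$ has normal crossings. Sections \ref{sec-linear} and \ref{sec-main} then reach a contradiction, according to the sign of $K_X+D$.

We do not determine the best constant in Theorem \ref{thm-main}. If $X$ is not of linear type (Notation \ref{not-curves}), then Corollary \ref{cor-linear} replaces $6$ by $2$ and gives $c(X)=2\ell(X)$. For $X$ of linear type, our proof of Theorem \ref{thm-normal} gives no value for $c(X)$. This leaves the following question.

\begin{question}
Can the constant $6$ in Theorem \ref{thm-main} be replaced by $1$? Can $c(X)/\ell(X)$ in Theorem \ref{thm-normal} be taken to be an absolute constant?
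\end{question}

\section{Preliminary}

\begin{notation}\label{not-cover}
Let $f:Y\to X$ be a finite surjective morphism of normal projective $n$-folds, and let $A$ be very ample on $Y$.
\begin{itemize}
\item We put $N=\deg(f)$ and denote the ramification divisor by $R_f$. Pullback symbols are omitted when the map is clear.
\item On $Y_\reg$ we put $L_0=K_Y+(n+1)A$. The bundle $E$ of $1$-jets of $\OO(A)$ is generated by $H^0(Y,A)$, has determinant $\OO(L_0)$, and fits into
\[
0\to\OO\to E^\vee(A)\to T_Y\to0 .
\]
\item A Cartier divisor $L$ on $Y$ is \emph{admissible} if $L-L_0$ is globally generated on $Y_\reg$.
\item Fix an ample $\mathbb Q$-divisor $h$ on $X$ and a rational number $\eps>0$. We call $(f,A,L)$ an \emph{$\eps$-cover} if $L$ is admissible and $\eps f^*h-L$ is ample. It is a \emph{smooth} $\eps$-cover if moreover $Y$ is smooth and $L=L_0$.
\item \emph{Normal crossings} is meant in the analytic local sense. A reduced divisor $D$ on a manifold is \emph{free} if the reflexive sheaf $\Omega^1(\log D)$ of \cite{Sai80} is locally free. We write $\mathcal J(\cdot)$ for multiplier ideals.
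\end{itemize}
\end{notation}

\begin{notation}\label{not-curves}
Let $X$ be a Fano manifold of dimension $n$ and of Picard number $1$. Recall that $X$ is simply connected, that $\operatorname{Pic}(X)\cong\mathbb Z$, and that $H^0(X,\Omega_X^q)=0$ for $q>0$. We refer to \cite[Chapter II]{Kol96} for the facts on rational curves below.
\begin{itemize}
\item Put $\ell=\ell(X)$, $k=\ell-1$ and $h=-K_X/\ell$.
\item The non-free rational curves of $h$-degree $\le1$ form finitely many families, none of them dominant. Let $\Sigma$ be the closure of their union, let $X_0=X\setminus\Sigma$, and let $D$ be the reduced divisorial part of $\Sigma$.
\item Fix a component $\mathcal K$ of $\operatorname{RatCurves}^n(X)$ containing a free curve of $h$-degree $1$, with universal family $\mathcal V\to\mathcal K$. A general member avoids any given subset of codimension $2$ and meets any given divisor transversally.
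\item Let $\mathcal V_0\subseteq\mathcal V$ be the preimage of $X_0$. A rational curve of $h$-degree $\le1$ which meets $X_0$ is free, and so has $h$-degree exactly $1$. Hence $\mathcal V_0\to X_0$ is smooth and projective, of relative dimension $k-1$.
\item The $\PP^1$-bundle $\mathcal S=\mathcal V_0\times_{\mathcal K}\mathcal V\to\mathcal V_0$ has the diagonal section $\sigma$, and the second factor gives a smooth morphism $\varphi:\mathcal S\to X$. Let $\psi$ be the conormal bundle of $\sigma$.
\item We say that $X$ is of \emph{linear type} (for $\mathcal K$) if $(T,\psi)\cong(\PP^{k-1},\OO(1))$ for every component $T$ of a general fibre of $\mathcal V_0\to X_0$. This is automatic when $k=1$.
\end{itemize}
\end{notation}

We begin with a supply of twisted vector fields on the source. Part (1) is the classical argument with double point divisors.

\begin{lemma}\label{lem-fields}
Let $Y$ be a normal projective variety and $A$ a very ample divisor of degree $d$.
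\begin{enumerate}
\item The divisor $(d-1)A$ is admissible.
\item Let $L$ be admissible. There is a map $\OO(A-L)^{\oplus r}\to T_Y=\Omega_Y^\vee$, surjective on $Y_\reg$, with the following property. If $C\to Y_\reg$ is a morphism from a smooth projective curve and $M$ is a line bundle on $C$ with $\deg M>2L\cdot C$, then
\[
H^0(C,\omega_C\otimes M(A-L))^{\oplus r}\to H^0(C,\omega_C\otimes M\otimes T_Y)
\]
is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $y\in Y_\reg$. A general projection to $\PP^{n+1}$ maps $Y$ finitely and birationally onto a hypersurface of degree $d$ which is smooth at the image of $y$. Its conductor is a member of $|(d-n-2)A-K_Y|$ avoiding $y$.

(2) Since $E^\vee=(\bigwedge^nE)(-L_0)$, there are surjections on $Y_\reg$
\[
H^0(L-L_0)\otimes\OO(A-L)\to\OO(A-L_0),\qquad
\textstyle\bigwedge^nH^0(A)\otimes\OO(A-L_0)\to E^\vee(A),
\]
and $E^\vee(A)\to T_Y$. Composing them gives the required map, which extends to $Y$ by normality. It is enough to show that each of the three maps, tensored with $\omega_C\otimes M$, is surjective on global sections over $C$.

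Two general sections generate $L-L_0$ along $C$, and the resulting surjection onto $\OO(A-L_0)$ has kernel $\OO(A+L_0-2L)$. Next, $n+2$ general sections generate $E$ along $C$. If $V=\mathbb C^{n+2}$, then $E^\vee|_C$ is the kernel of a surjection $V^\vee\otimes\OO_C\to\OO_C(L_0)$, and the Koszul complex gives
\[
\textstyle\bigwedge^3V^\vee\otimes\OO_C(A-2L_0)\to\bigwedge^nV\otimes\OO_C(A-L_0)\to E^\vee(A)|_C\to0 .
\]
The third map has kernel $\OO$. As $0\le L_0\cdot C\le L\cdot C$, each of the three kernels is a quotient of a sum of line bundles of degree $\ge-2L\cdot C$. So its tensor product with $\omega_C\otimes M$ has no $H^1$.
\end{proof}

The next lemma is a variant of the vanishing theorems of Griffiths and Skoda. What matters for us is that the coefficient of $\det W$ is the fibre dimension, not the rank.

\begin{lemma}\label{lem-vanishing}
Let $g:Z\to U$ be a projective morphism from a smooth variety with fibres of dimension $\le k$, where $k\ge1$. Let $W$ be a globally generated vector bundle, $\Theta$ an effective $\mathbb Q$-divisor, and $M$ a line bundle such that $M-\Theta-k\det W$ is $g$-ample. Then
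\[
R^ig_*\bigl(\omega_Z\otimes W^\vee\otimes M\otimes\mathcal J(\Theta)\bigr)=0\qquad(i>0).
\]
\end{lemma}

\begin{proof}
Adding trivial summands, we may assume that $r=\operatorname{rk}W\ge k$. Along a given fibre, $r-k$ general sections of $W$ are everywhere independent. After shrinking $U$, we get an exact sequence $0\to W_0^\vee\to W^\vee\to\OO^{\oplus(r-k)}\to0$, where $W_0$ is globally generated of rank $k$. Relative Nadel vanishing applies to the trivial quotient.

Put $W_1=\bigwedge^{k-1}W_0$ and $M'=M-k\det W$. Then $W_1$ is globally generated of rank $k$, and $W_0^\vee\otimes M=W_1\otimes\det W_1\otimes M'$. Hence $\omega_Z\otimes W_0^\vee\otimes M\otimes\mathcal J(\Theta)$ is the derived direct image of $\omega_{\PP(W_1)}\otimes\OO(k+1)\otimes M'\otimes\mathcal J(\Theta)$. Since $\OO(k+1)+M'-\Theta$ is ample over $U$, Nadel vanishing applies again.
\end{proof}

For a finite surjective map $f:Y\to X$ of manifolds, there is a trace $f_*\Omega^q_Y\to\Omega^q_X$, and its composition with the pullback is multiplication by $\deg(f)$. We need two logarithmic refinements.

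\begin{lemma}\label{lem-trace}
Let $f:Y\to X$ be a finite surjective map of complex manifolds, let $D\subseteq X$ be a reduced divisor, and put $G=(f^*D)_{\mathrm{red}}$.
\begin{enumerate}
\item If $f^*D\ge2G$, then $D$ is free.
\item If $f^*D\ge6G$ and $D$ has normal crossings, then $\Omega^q_X(\log D)(-D)$ is a direct summand of $f_*\bigl(\Omega^q_Y\otimes\mathcal J(\frac16f^*D)\bigr)$ for every $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a general point of $D=\{z=0\}$, the map $f$ has the local form
\begin{equation}\label{eq-local}
(w,x_2,\dots,x_n)\mapsto(z=w^e,x_2,\dots,x_n).
\end{equation}
There $\Omega_X^q(\log D)(-D)$ is generated by the forms $dz\wedge dx_I$ and $z\,dx_J$. The trace of a function divisible by $w$ is divisible by $z$. By reflexivity, the trace therefore maps $f_*\Omega^q_Y(-G)$ into $\Omega^q_X(\log D)(-D)$.

(1) If $e\ge2$, then the pullbacks of $dz$ and $z\,dx_j$ are divisible by $w$. So $\Omega^1_X(\log D)(-D)$ is a direct summand of $f_*\Omega_Y^1(-G)$, which is locally free because $f$ is flat.

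(2) We have $\mathcal J(\frac16f^*D)\subseteq\OO(-G)$, so it remains to consider the pullback. Let $F$ be a local equation of $D$, let $\alpha$ be a logarithmic $q$-form, and let $\beta$ be a local holomorphic $(n-q)$-form on $Y$. On a log resolution, $f^*\alpha\wedge\beta$ has at most simple poles, all lying over $D$. Hence $|F\circ f|^{-1/6}f^*(F\alpha)\wedge\beta$ is locally square integrable. Thus the coefficients of $f^*(F\alpha)$ lie in the multiplier ideal.
\end{proof}

\section{Cones of rational curves, Proof of Theorem \ref{thm-quadric}}\label{sec-cones}

In this section we show that an $\eps$-cover makes the deformations of a rational curve through a fixed point positive. Both $X$ and $Y$ may be singular in the following proposition.

\begin{proposition}\label{prop-cone}
Let $(f,A,L)$ be an $\eps$-cover of $(X,h)$ with $\eps<\frac12$. Let $\pi:S\to B$ be a $\PP^1$-bundle over a smooth projective curve, with general fibre $F$ and a section $\sigma$ such that $s:=-\sigma^2>0$. Let $\varphi:S\to X_\reg$ be a morphism such that
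\begin{enumerate}
\item $h\cdot F=1$, and $\varphi(\sigma)$ is a point over which $f$ is \'etale;
\item the curve $F'=F\times_XY$ is smooth and maps to $Y_\reg$.
\end{enumerate}
Then every quotient line bundle of $\mathcal G=\pi_*(\varphi^*T_X(-\sigma))$ has degree $\ge(1-\eps)s>s/2$.
\end{proposition}

\begin{proof}
Let $\psi$ be the conormal bundle of $\sigma$, which has degree $s$. We have $\varphi^*h\equiv\sigma+sF$ and $\omega_{S/B}=\OO(-2\sigma)\otimes\pi^*\psi^{-1}$. Thus
\[
\mathcal G\otimes\psi^{-1}=\pi_*\bigl(\omega_{S/B}(\sigma)\otimes\varphi^*T_X\bigr).
\]
Suppose that this sheaf has a quotient line bundle $Q$ with $\deg Q<-\eps s$.

Resolve the union of the components of $S\times_XY$ which dominate $S$, without changing its smooth locus. We obtain a possibly disconnected surface $S'$ with a morphism $\pi':S'\to B$ whose general fibre is $F'$. The pullback $\sigma'$ of $\sigma$ is a disjoint union of sections. Put
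\[
\mathcal W=\pi'_*\bigl(\omega_{S'/B}(\sigma'+A-L)\bigr).
\]
The map of Lemma \ref{lem-fields}, the differential $df$, and the trace on canonical sheaves give a map $\mathcal W^{\oplus r}\to\mathcal G\otimes\psi^{-1}$. At a general point of $B$ it is the composite
\[
H^0\bigl(\omega_{F'}(\sigma'+A-L)\bigr)^{\oplus r}\to H^0\bigl(\omega_{F'}(\sigma')\otimes T_Y\bigr)\to H^0\bigl(\omega_F(\sigma)\otimes T_X\bigr).
\]
The first arrow is surjective by Lemma \ref{lem-fields}, since $\sigma'\cdot C=f^*h\cdot C>2L\cdot C$ for each component $C$ of $F'$. The second is obtained by restricting $f_*(\omega_{Y/X}\otimes T_Y)\to T_X$ to $F$ and twisting. This last map is the trace on $(n-1)$-forms tensored with $\omega_X^{-1}$, so it is split surjective near $\varphi(F)$. Hence the second arrow is surjective too.

We obtain a nonzero map $\mathcal W\to Q$. By Serre duality, $H^1(B,\omega_B\otimes\mathcal W\otimes Q^{-1})\ne0$, and the Leray spectral sequence gives
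\[
H^1\bigl(S',K_{S'}+\sigma'+A-L-\pi'^*Q\bigr)\ne0 .
\]
On the other hand,
\[
\sigma'+A-L-\pi'^*Q\equiv(1-\eps)\sigma'+(\eps f^*h-L+A)+(-\deg Q-\eps s)F'.
\]
The first summand is a klt boundary and the third is nef. The second is nef and big on each component, because $(\varphi^*h)^2=s>0$ makes $\varphi$ generically finite. This contradicts the Kawamata--Viehweg vanishing theorem.
\end{proof}

\begin{corollary}\label{cor-linear}
If a Fano manifold $X$ of Picard number $1$ has an $\eps$-cover with $\eps<\frac12$, then $X$ is of linear type.
\end{corollary}

\begin{proof}
We may assume that $p=k-1\ge1$. Let $T$ be a component of a general fibre of $\mathcal V_0\to X_0$. By freeness and generic smoothness, the curves in a dense open subset $T^\circ\subseteq T$ satisfy condition (2) of Proposition \ref{prop-cone}. For a nonconstant map $B\to T$ from a smooth projective curve, the surface $\mathcal S_B$ maps onto a surface in $X$, so $s=\psi\cdot B=(\varphi^*h)^2>0$. Hence the proposition applies whenever the image of $B$ meets $T^\circ$.

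Let $\pi:\mathcal S_T\to T$ be the projection. As all the curves are free, $\mathcal G=\pi_*(\varphi^*T_X(-\sigma))$ is a vector bundle of rank $p+2$ whose formation commutes with base change. The deformation theory of pointed curves gives
\begin{equation}\label{eq-G}
0\to\pi_*\bigl(T_{\mathcal S_T/T}(-\sigma)\bigr)\to\mathcal G\to T_T\to0,
\end{equation}
where the first term is an extension of $\OO_T$ by $\psi$.

Applying Proposition \ref{prop-cone} to $B$ and to all its finite covers, we see that $\mathcal G|_B$ is ample. So $T_T$ is ample on every curve meeting $T^\circ$. Mori's theorem \cite[V.3.2]{Kol96} says that a projective manifold is a projective space if its canonical divisor is not nef and its tangent bundle is ample on all rational curves through one point. Thus $T\cong\PP^p$.

Now take for $B$ a general line in $T$. By \eqref{eq-G}, we have $\deg\mathcal G|_B=s+p+1$. Each of the $p+2$ summands of $\mathcal G|_B$ has degree $\ge(s+1)/2$. This gives $ps\le p$, and so $s=1$.
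\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quadric}]
Take $h=\OO_X(1)$ and $L=(d-1)A$. If $m>2(d-1)$, then $(f,A,L)$ is an $\eps$-cover for some $\eps<\frac12$.

By the assumption on the rank, a general three-dimensional linear section $Q^3$ of $X$ is a smooth quadric contained in $X_\reg$. The lines of $Q^3$ through a point form a ruled surface $S\to B\cong\PP^1$ with $s=2$. The group $\operatorname{Aut}(X)$ acts transitively on $X_\reg$. By Kleiman's transversality theorem, a general translate of $S\to Q^3\subseteq X$ satisfies the hypotheses of Proposition \ref{prop-cone}.

Since $H^1(Q^3,T_{Q^3}(-1))=0$, the bundle $T_{Q^3}$ is a direct summand of $T_X|_{Q^3}$. By \eqref{eq-G} for $Q^3$, the bundle $\mathcal G$ then has a direct summand of rank $3$ and degree $4$. So it has a quotient line bundle of degree $\le1=s/2$, a contradiction.
\end{proof}

\section{Ramification along non-free rational curves}\label{sec-ram}

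Let $X$ be a Fano manifold of Picard number $1$, and let $D$ be as in Notation \ref{not-curves}. The aim of this section is the following proposition.

\begin{proposition}\label{prop-nc}
If $X$ has a smooth $\frac16$-cover $f$, then $D$ has normal crossings, and $f$ has ramification index $>6$ along every component of $f^{-1}(D)$.
\end{proposition}

Each component $D_i$ of $D$ is dominated by a family of non-free rational curves of $h$-degree $\le1$. Let $\gamma:\PP^1\to D_i$ be a general member, and let $\mathcal N_\gamma$ be the image of $\gamma^*T_X\to\gamma^*\OO(D_i)$. The deformations of $\gamma$ in its family generate the kernel of this map at a general point, so the kernel is nef. Since $\gamma^*T_X$ is not nef, we get
\begin{equation}\label{eq-negative}
\deg\mathcal N_\gamma\le-1 .
\end{equation}
The curve $\gamma$ may pass through bad singularities of $D_i$. To get around them, we work on the projectivized tangent bundle.

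\begin{lemma}\label{lem-average}
For every $\eps$-cover of $X$, we have $\frac1Nf_*R_f\ge(1-\eps)D$.
\end{lemma}

\begin{proof}
Let $r$ be the coefficient of $D_i$ in $f_*R_f$. Choose $x\in\gamma(\PP^1)$ general in $D_i$. At each $y\in f^{-1}(x)$, the map $f$ has the form \eqref{eq-local} with some exponent $e_y$, and $r=\sum_y(e_y-1)$. By Lemma \ref{lem-fields}, there is a section $v$ of $T_Y(L)$ whose $\partial_w$-component is nonzero at all these points.

Let $q:\mathbf P=\PP(T_X)\to X$ be the bundle of cotangent lines, with tautological subbundle
\[
\OO(-\zeta)\subseteq q^*\Omega_X\subseteq\Omega_{\mathbf P}.
\]
Pairing $df(v)$ with covectors gives a section of $\zeta+L$ on $\mathbf P\times_XY$. Its norm is a section $\Xi$ of $N\zeta+q^*f_*L$ on $\mathbf P$. The quotient $\gamma^*T_X\to\mathcal N_\gamma$ defines a lift $\tilde\gamma:\PP^1\to\mathbf P$ with $\tilde\gamma^*\OO(\zeta)=\mathcal N_\gamma$.

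Near the point of $\tilde\gamma$ over $x$, write covectors as $dz+\sum_{j\ge2}\eta_jdx_j$. Then $\tilde\gamma$ lies in $\Lambda=\{z=\eta_2=\dots=\eta_n=0\}$. Write $v=v_1\partial_w+\sum v_j\partial_{x_j}$ near $y$, and put $e=e_y$. The factor of $\Xi$ coming from $y$ is
\[
\prod_{w^e=z}\Bigl(ew^{e-1}v_1+\sum_{j\ge2}\eta_jv_j\Bigr).
\]
Give weight $1$ to $z$ and to the $\eta_j$, and weight $1/e$ to $w$. The part of lowest weight in this product is $z^{e-1}$ times a unit in $x_2,\dots,x_n$. Therefore
\[
\Xi\equiv(\text{unit})\cdot z^r\pmod{I_\Lambda^{r+1}}.
\]

So $\Xi$ has multiplicity $r$ at a general point of $\tilde\gamma$, and hence multiplicity $\ge r$ at every point of $\tilde\gamma$. Its $r$-jet is then a nonzero section of $\tilde\gamma^*\bigl(S^r\Omega_{\mathbf P}(N\zeta+q^*f_*L)\bigr)$. At a general point, this section is a multiple of $(dz)^r$, and $dz$ spans $\OO(-\zeta)$ along $\Lambda$. As $\OO(-r\zeta)$ is a subbundle of $S^r\Omega_{\mathbf P}$, we obtain a nonzero section of $\tilde\gamma^*\OO((N-r)\zeta+q^*f_*L)$. By \eqref{eq-negative},
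\[
N-r\le f_*L\cdot\gamma\le\eps N\,h\cdot\gamma\le\eps N .
\]
Here the middle inequality holds because $f_*(\eps f^*h-L)$ is $\mathbb Q$-effective and $\rho(X)=1$.
\end{proof}

We also need a bound for each ramification index separately.

\begin{lemma}\label{lem-each}
Let $f$ be a smooth $\eps$-cover of $X$ with $\eps<1$, and let $e$ be its ramification index along a component $G_j$ of $f^{-1}(D)$. Then $e\ge2$. If $D$ has normal crossings, then $e>1/\eps$.
\end{lemma}

\begin{proof}
Take $\gamma$ in $D_i=f(G_j)$ as above. Choose a finite cover $C\to\PP^1$, say of degree $a$, and a lift $C\to G_j$ of $\gamma$ passing through a general point of $G_j$. Suppose that there is a nonzero map $\mathcal N_\gamma^{-1}|_C\to S^e\Omega_Y|_C$. Since $T_Y(L)$ is globally generated, \eqref{eq-negative} then gives $a\le eL\cdot C<e\eps a$, that is, $e>1/\eps$.

If $e=1$, the pullback of $1$-forms is such a map, and we get the contradiction $1>1/\eps$. Now assume that $D$ has normal crossings. Then $\gamma$ locally lies on a unique smooth branch $\{z=0\}$ of $D$, and $dz$ generates $\mathcal N_\gamma^{-1}$. The function $z\circ f$ has multiplicity $e$ at general points of the corresponding piece of $C$, hence multiplicity $\ge e$ all along it. Sending $dz$ to the $e$-jet of $z\circ f$ is independent of the choice of $z$, and gives the desired map.
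\end{proof}

The next criterion is related to Faber's problem on free divisors with normal crossings in codimension one \cite{Fab15}. Its proof uses logarithmic residues as in \cite{Sai80} and \cite{GS14}, and a local form of the connectedness argument of Fulton and Hansen \cite{FH79}.

\begin{lemma}\label{lem-nc}
Let $f:Y\to X$ be any finite surjective morphism of smooth projective varieties, and let $D\subseteq X$ be a reduced divisor. Suppose that $(X,\frac56D)$ is klt and that $f$ is ramified along every component of $f^{-1}(D)$. Then $D$ has normal crossings.
\end{lemma}

\begin{proof}
We use induction on $n=\dim X$. A reduced plane curve singularity other than a node has log canonical threshold $\le\frac56$, so we may assume that $n\ge3$.

By Bertini's theorems, the hypotheses pass to a general hyperplane section $X_1$, and the normalization of $D$ restricts to that of $D\cap X_1$. By induction, the branches of $D$ at any point of $X_1$ are smooth with independent conormal directions. So $D$ has normal crossings away from finitely many points. Let $x$ be one of these points, and let $\mathfrak m$ be its maximal ideal.

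Let $D'$ be any union of analytic branches of $D$ at $x$, with normalization $\widetilde D'$. It is free by Lemma \ref{lem-trace}(1). The residue sequence
\begin{equation}\label{eq-residue}
0\to\Omega^1_X\to\Omega^1_X(\log D')\to\OO_{\widetilde D'}\to0
\end{equation}
is exact away from $x$. It is exact at $x$ as well, since sections of all three sheaves extend across $x$, and $H^1(\OO)$ vanishes on a punctured ball of dimension $\ge3$.

We claim that each single branch $D'$ is smooth. Suppose not. Then every vector field tangent to $D'$ vanishes at $x$, since otherwise its flow would identify the irreducible germ $D'$ with a normal crossing germ. By duality, $\Omega^1_X\subseteq\mathfrak m\,\Omega_X^1(\log D')$, and \eqref{eq-residue} gives
\begin{equation}\label{eq-generators}
\dim_{\mathbb C}\OO_{\widetilde D'}/\mathfrak m\OO_{\widetilde D'}=n .
\end{equation}

Assume first that $n=3$. The local ring $\OO_{\widetilde D'}$ is Cohen--Macaulay, so $\OO_{\widetilde D'}/(x_1,x_2)$ has length $\operatorname{mult}_xD'$ for general coordinates $x_1,x_2,x_3$. This multiplicity is $\ge3$ by \eqref{eq-generators}, and it is $<18/5$ by the klt condition. Hence it equals $3$, and $x_3=a_1x_1+a_2x_2$ with $a_i\in\OO_{\widetilde D'}$. After a linear change of $x_3$, both $a_i$ lie in the maximal ideal. The tangent cone of $D'$ is then supported on $\{x_3=0\}$, so $D'$ has an equation $x_3^3+(\text{terms of order}\ge4)$. The monomial valuation with weights $(3,3,4)$ has log discrepancy $\le10-\frac56\cdot12=0$ for $(X,\frac56D)$, a contradiction.

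Assume next that $n\ge4$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{Gro68}, at most $\delta-2$ equations in a complete local domain of dimension $\delta$ define a connected punctured spectrum. Now $\widetilde D'\times_X\widetilde D'$ is defined by $n$ equations in the normal germ $\widetilde D'\times\widetilde D'$ of dimension $2n-2$. So it stays connected after removing the closed point. There the diagonal is open and closed, because $\widetilde D'\to X$ is unramified away from $x$. Thus $\widetilde D'\to X$ is injective, and $D'$ has an isolated singularity. Then $D'$ is normal, which contradicts \eqref{eq-generators}. The claim follows.

Let $z_1,\dots,z_r$ be equations of the branches of $D$. By \eqref{eq-residue} for $D$, the forms $dz_i/z_i$ are independent modulo $\mathfrak m$, and they generate $\Omega_X^1(\log D)$ together with $\Omega^1_X$. So they can be completed to a basis by holomorphic forms. The wedge product of a basis generates $\omega_X(D)$, and therefore $dz_1\wedge\dots\wedge dz_r\ne0$ at $x$.
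\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nc}]
We first check that $(X,\frac1Nf_*R_f)$ is klt (cf.~\cite[\S3.1]{Yos26}). Let $F$ be a prime divisor over $X$ with log discrepancy $a(F)$. Let $F_j$ be the divisors over $Y$ lying above it, with ramification indices $e_j$ and residue degrees $d_j$. Then $e_ja(F)=a(F_j)+\ord_{F_j}R_f$, and $a(F_j)>0$. Hence
\[
\ord_F(f_*R_f)=\sum d_j\ord_{F_j}R_f<\sum d_je_j\,a(F)=Na(F).
\]
By Lemma \ref{lem-average}, the pair $(X,\frac56D)$ is klt. The first part of Lemma \ref{lem-each} and Lemma \ref{lem-nc} show that $D$ has normal crossings. The second part of Lemma \ref{lem-each} then bounds the indices.
\end{proof}

\section{Fano manifolds of linear type}\label{sec-linear}

In this section $X$ is a Fano manifold of Picard number $1$ and of linear type. No cover is involved. Let $\mathcal V_0\to U\to X_0$ be the Stein factorization, so that $U$ is irreducible and $\mu:U\to X_0$ is finite \'etale. For general fibres, the next lemma is essentially due to Araujo \cite{Ara06}. We need it for all fibres.

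\begin{lemma}\label{lem-spaces}
There are a Zariski locally trivial $\PP^k$-bundle $\mathcal P\to U$ with a section $o$, and a smooth morphism $\Phi:\mathcal P\to X$ with $\Phi\circ o=\mu$, with the following properties.
\begin{enumerate}
\item The curves parametrized by $\mathcal V_0$ are the lines through $o$ in the fibres. In particular, $\Phi^*h$ has degree $1$ on lines.
\item On every fibre $P$, the map $\Phi|_P$ is an immersion with trivial normal bundle $\mathcal N_P$.
\end{enumerate}
Moreover, $k<n$ unless $X\cong\PP^n$.
\end{lemma}

\begin{proof}
On a general fibre $T$ of $\mathcal V_0\to U$, we have $-K_T\equiv k\psi$, and $\psi$ is numerically a positive multiple of a fixed relatively ample class. These relations persist on all fibres. By the theorem of Kobayashi and Ochiai \cite{KO73}, every fibre is $(\PP^{k-1},\OO(1))$.

Thus each fibre of $\mathcal S\to U$ is $\PP(\OO\oplus\OO(1))$ over $\PP^{k-1}$, which is the blow-up of $\PP^k$ at a point. The line bundle $\OO(\sigma)\otimes\psi$ defines the blow-down $\mathcal S\to\mathcal P$ over $U$, taking $\sigma$ to a section $o$. The map $\varphi$ is constant on its fibres and descends to $\Phi$. The latter is smooth away from $o$ because $\varphi$ is smooth, and along $o$ because $\mu$ is \'etale.

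As $\Phi|_P$ is finite, $T_P\to\Phi^*T_X|_P$ is an injective map of sheaves. Its cokernel $\mathcal N_P$ has projective dimension $\le1$, and $c_1(\mathcal N_P)=0$ since $\ell=k+1$. Since $\Phi$ is smooth, $\mathcal N_P$ is a quotient of the trivial normal bundle of $P$ in $\mathcal P$. Hence $\mathcal N_P$ modulo torsion is globally generated with $c_1\le0$, so it is trivial, and the torsion is supported in codimension $\ge2$. The bound on the projective dimension forces the torsion to vanish. This proves (2). If $k=n$, then $P\to X$ is \'etale, and hence an isomorphism.
\end{proof}

\begin{proposition}\label{prop-logfano}
If $(X,D)$ is log canonical and $-(K_X+D)$ is ample, then $X\cong\PP^n$.
\end{proposition}

\begin{proof}
We first show that $U=X_0$. Let $W$ be the normalization of $X$ in the Galois closure of $\mathbb C(U)$, and let $\Gamma$ be the Galois group. By purity, $W\to X$ is \'etale outside $D$. Since $X$ is simply connected, $\Gamma$ is generated by the inertia groups of the components of the reduced preimage $D_W$ of $D$. In particular, we may assume that $D\ne0$.

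The pair $(W,D_W)$ is log canonical and $-(K_W+D_W)$ is ample. By \cite[Theorems 9.1 and 11.1]{Fuj11}, an intersection of its log canonical centres is a union of such centres, and $H^1(W,I_Z)=0$ for every union $Z$ of centres. So every such union is connected, and there is a unique minimal centre. A point of it lies on all components of $D_W$, and is therefore fixed by $\Gamma$. Hence $\Gamma$ is a quotient of a local fundamental group of $X\setminus D$.

Since $(X,D)$ is log canonical, $D$ has normal crossings outside a subset of codimension $3$ in $X$. By the theorem of L\^e and Saito \cite{LS84}, the local fundamental groups of the complement of such a divisor are abelian. So $\Gamma$ is abelian and $U\to X_0$ is Galois. A general member $\gamma:\PP^1\to X$ of $\mathcal K$ meets every component of $D$ transversally, and its restriction to $\gamma^{-1}(X_0)$ lifts to $\mathcal V_0$, hence to $U$. Thus all inertia groups are trivial, and $U=X_0$.

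The tangent spaces of the fibres of $\mathcal P$ along $o$ now define a saturated subsheaf $\mathcal F\subseteq T_X$ of rank $k$. It is a subbundle along a general $\gamma$. If $\gamma(t)=x\in X_0$, then $\gamma$ is a line in the fibre $P_x$. By Lemma \ref{lem-spaces}(2), $\mathcal F_x$ is then the fibre at $t$ of the maximal ample subbundle of $\gamma^*T_X$. So $\gamma^*\mathcal F$ is this subbundle, and $\gamma^*(T_X/\mathcal F)$ is trivial. Since $\operatorname{Pic}(X)\cong\mathbb Z$, the subsheaf $\det(T_X/\mathcal F)^\vee$ of $\Omega_X^{n-k}$ is trivial. This gives a nonzero holomorphic $(n-k)$-form on $X$, and so $k=n$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

Suppose throughout this section that Theorem \ref{thm-main} fails, so that $X\not\cong\PP^n$ has a smooth $\frac16$-cover $(f,A,L)$. Then $X$ is of linear type by Corollary \ref{cor-linear}, and $D$ has normal crossings by Proposition \ref{prop-nc}. Write $D\equiv bh$. Then $b$ is an integer, and $b\ge k+1$ by Proposition \ref{prop-logfano}. We use the family $\Phi:\mathcal P\to X$ of Lemma \ref{lem-spaces} and put $\mathcal E=\Phi^*\Omega^1_X(\log D)$.

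\begin{lemma}\label{lem-ranges}
For every fibre $P\cong\PP^k$ of $\mathcal P\to U$, we have
\begin{align}
H^i(P,\mathcal E(t))&=0\quad\text{for } i<k \text{ and } t\le-\tfrac{b+k}{6},\label{eq-low}\\
H^i(P,\mathcal E(t))&=0\quad\text{for } i>0 \text{ and } t\ge-b+\tfrac{b+k+1}{6}.\label{eq-high}
\end{align}
\end{lemma}

\begin{proof}
The variety $Z=\mathcal P\times_XY$ is smooth over $Y$. The fibres of $g:Z\to U$ have dimension $k$ and are finite over $Y$, so $\OO(1)-6L$ is $g$-ample. The line bundle $\omega_{\mathcal P/X}$ has degree $0$ on the fibres of $\mathcal P\to U$. Working locally on $U$, we may thus identify $\omega_Z$ with the pullback of $\omega_Y$.

Let $\Theta$ be the pullback of $\frac16D$ to $Z$. It is numerically equivalent to $\frac b6\OO(1)$ over $U$, and $\mathcal J=\mathcal J(\Theta)$ is the pullback of $\mathcal J(\frac16f^*D)$. Proposition \ref{prop-nc} allows us to apply Lemma \ref{lem-trace}(2). Together with cohomology and base change, it gives the implication
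\begin{multline}\label{eq-transfer}
R^ig_*\bigl(\Omega_Y^q\otimes\OO(a)\otimes\mathcal J\bigr)=0\text{ for all }i>0\\
\Longrightarrow\quad H^i\bigl(P,\textstyle\bigwedge^q\mathcal E\otimes\OO(a-b)\bigr)=0\text{ for all }i>0 .
\end{multline}

Take first $q=n-1$ and $a\ge(b+k)/6$. Then $\OO(a)-\Theta-kL$ is $g$-ample. Apply Lemma \ref{lem-vanishing}, with $W=\OO$ and $W=E$, to the first two terms of
\[
0\to\omega_Y\to\omega_Y\otimes E^\vee(A)\to\Omega_Y^{n-1}\to0 .
\]
It follows that the hypothesis of \eqref{eq-transfer} holds. On $P$ we have $\bigwedge^{n-1}\mathcal E\otimes\OO(-b)=\omega_P\otimes\mathcal E^\vee$, so Serre duality gives \eqref{eq-low}.

Take next $q=1$ and $a\ge(b+k+1)/6$. Let $W_1^\vee$ and $W_2^\vee$ be the kernels of the evaluation maps from $H^0(A)\otimes\OO_Y$ to $E$ and to $\OO(A)$. Then $W_1$ and $W_2$ are globally generated, with determinants $L$ and $A$, and there is an exact sequence
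\[
0\to W_1^\vee\to W_2^\vee\to\Omega_Y(A)\to0 .
\]
Put $M=\OO(a)-K_Y-A$. The class $\Delta=\OO(a)-\Theta-(k+1)L$ is $g$-ample, and hence so are
\[
M-\Theta-kL=\Delta+nA\quad\text{and}\quad M-\Theta-kA=\Delta+kL+(n-k)A .
\]
By Lemma \ref{lem-vanishing}, the hypothesis of \eqref{eq-transfer} holds again. This gives \eqref{eq-high}.
\end{proof}

\begin{lemma}\label{lem-trivial}
We have $K_X+D\sim0$, and $\mathcal E$ is trivial on every fibre $P$. The divisor $\Phi^{-1}(D)$ has relative normal crossings over $U$, and it cuts out $k+1$ hyperplanes in general position on a general fibre.
\end{lemma}

\begin{proof}
On a general fibre, $D_P=\Phi^{-1}(D)\cap P$ has normal crossings by generic smoothness, and there is an exact sequence
\begin{equation}\label{eq-conormal}
0\to\mathcal N_P^\vee\to\mathcal E|_P\to\Omega^1_P(\log D_P)\to0 .
\end{equation}

Suppose that $k=1$. By Lemma \ref{lem-ranges}, $\mathcal E(t)$ has no cohomology on any fibre when $-(5b-2)/6\le t\le-(b+1)/6$. If $b\ge3$, this interval contains two integers, which is impossible by Riemann--Roch. Thus $b=2$, and the value $t=-1$ shows that $\mathcal E$ is trivial on every fibre.

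Suppose that $k\ge2$. Since $b\ge k+1$, the ranges in \eqref{eq-low} and \eqref{eq-high} contain all $t\le-b/3$ and all $t\ge-2b/3$, respectively. So $H^i(P,\mathcal E(t))=0$ for $0<i<k$ and all $t$. By Horrocks' criterion, $\mathcal E|_P\cong\bigoplus\OO(a_j)$ on every fibre, where $\sum a_j=b-k-1\ge0$. On a general fibre, the residue sequence gives $H^0(\Omega^1_P(\log D_P)(-1))=0$, and so all $a_j\le0$ by \eqref{eq-conormal}. Hence $b=k+1$, and all $a_j$ vanish on a general fibre. The second Chern character shows that $\sum a_j^2$ does not depend on the fibre. So the $a_j$ vanish on every fibre.

In both cases $b=k+1$, which means that $K_X+D\sim0$. By \eqref{eq-conormal}, we have $h^0(\Omega_P^1(\log D_P))=k$ on a general fibre. So $D_P$ has $k+1$ components, and they must be hyperplanes.

Finally, let $P$ be any fibre. It is not contained in $\Phi^{-1}(D)$, since $o$ maps to $X_0$. So $\mathcal N_P^\vee\to\mathcal E|_P$ is a generically injective map of trivial bundles, and it is therefore injective at every point. If $z_1,\dots,z_r$ define the branches of $D$ at a point, then the $dz_i$ span the kernel of $\Omega^1_X\to\Omega_X^1(\log D)$ at that point. This span meets $\mathcal N_P^\vee$ trivially. Hence the $z_i$ restrict to part of a coordinate system on $P$, as required.
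\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We shall construct a nonzero holomorphic $(n-k)$-form on $X$. This is a contradiction, since $k<n$.

\emph{Step 1: a form on a cover of $X_0$.} Let $\omega$ generate $\omega_X(D)$. Let $D^{[k]}$ parametrize the points of $X$ together with an ordered choice of $k$ distinct local branches of $D$. It is smooth and projective of pure dimension $n-k$. The iterated residue $\Res\omega$ is a logarithmic top form on $D^{[k]}$. It is regular and nonzero at the points lying on exactly $k$ branches.

By Lemma \ref{lem-trivial}, $\mathcal P\times_XD^{[k]}$ is nonempty and finite \'etale over $U$. Let $U'$ be a connected component, with its maps $\lambda:U'\to D^{[k]}$ and $\mu':U'\to U\to X_0$. A point $u\in U'$ determines a fibre $P_u$ with two marked points, namely the origin $o(u)$ and a point $w(u)$ lying on exactly $k$ branches. The tangent space of $D^{[k]}$ at $\lambda(u)$ is identified with the fibre of $\mathcal N_{P_u}$ at $w(u)$. As $\mathcal N_{P_u}$ is trivial, the value of $\Res\omega$ there extends uniquely to a nowhere vanishing section
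\[
\beta_u\in H^0(P_u,\det\mathcal N_{P_u}^\vee)\subseteq H^0(P_u,\Phi^*\Omega_X^{n-k}).
\]
Define a section $\beta$ of $\mu'^*\Omega_X^{n-k}=\Omega^{n-k}_{U'}$ by $\beta(u)=\beta_u(o(u))$.

The natural map $T_uU'\otimes\OO_{P_u}\to\mathcal N_{P_u}$ is a map of trivial bundles. So the pullback of $\beta_u$ to $T_uU'$ is the same at all points of $P_u$. Comparing the points $o(u)$ and $w(u)$, we find
\[
\beta=\lambda^*\Res\omega .
\]
In particular, $\beta$ has at most logarithmic poles along any divisor on any model of $U'$.

Let $\overline U$ be the normalization of $X$ in $\mathbb C(U')$. The divisors in $\overline U\setminus U'$ lie over $D$. At their general points, the logarithmic forms are the sections of the pullback of $\Omega^{n-k}_X(\log D)$, by \eqref{eq-local}. Hence $\beta$ extends to a section of this pullback on all of $\overline U$.

\emph{Step 2: descent to $X$.} Let $X'$ be the normalization of $X$ in the subfield of $\mathbb C(U')$ generated over $\mathbb C(X)$ by the coefficients of $\beta$. Then $\beta$ descends to a section of the pullback of $\Omega_X^{n-k}(\log D)$ to $X'$, and it takes distinct values at the points of a general fibre of $X'\to X$.

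Let $\gamma$ be a general member of $\mathcal K$. By Lemma \ref{lem-trivial}, the bundle $\gamma^*\Omega^{n-k}_X(\log D)$ is trivial. So $\beta$ is constant on each irreducible component of $\PP^1\times_XX'$, and each component has degree $1$ over $\PP^1$. Since $\gamma$ meets every component of $D$ transversally at general points, $X'\to X$ is unramified in codimension one. By purity and simple connectedness, $X'=X$. Thus $0\ne\beta\in H^0(X,\Omega_X^{n-k}(\log D))$.

\emph{Step 3: absence of poles.} For each $u\in U'$, the pullback of $\beta$ and the section $\beta_u$ are two sections of the trivial bundle $\bigwedge^{n-k}\mathcal E|_{P_u}$ which agree at $o(u)$. So they are equal, and the pullback of $\beta$ lies in $\Phi^*\Omega_X^{n-k}|_{P_u}$. Hence the residue of $\beta$ vanishes at the smooth points of $D$ lying in $\Phi(\mathcal P)$. This set is open and meets every component of $D$, because these components are ample. Therefore $\beta$ is holomorphic, which is the desired contradiction.

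This proves the first assertion. If $\rho(Y)=1$, it says that $6\ell(X)L+f^*K_X$ is nef. Taking top self-intersections and using $\ell(X)\le n$ gives the second.
\end{proof}

\section{Singular sources, Proof of Theorem \ref{thm-normal}}

For a normal source, Lemma \ref{lem-nc} is not available. We replace it by a limiting argument, which uses only Corollary \ref{cor-linear}, Lemma \ref{lem-average} and Proposition \ref{prop-logfano}.

\begin{proof}[Proof of Theorem \ref{thm-normal}]
Note that $n\ge3$. Suppose that no constant $c(X)$ exists. By Lemma \ref{lem-fields}(1), $X$ then has a sequence of $\eps$-covers $(f,A,L)$ with $\eps\to0$. In particular, $X$ is of linear type.

\emph{Step 1: $(X,D)$ is log canonical and $K_X+D\sim0$.} For each cover, choose a finite projection $g:Y\to\PP^n$ defined by sections of $A$. Its ramification divisor satisfies $R_g\sim K_Y+(n+1)A$, and $L-R_g$ is linearly equivalent to an effective divisor. Hence $\frac1Nf_*R_g$ is effective and numerically at most $\eps h$. As $f_*R_f\sim f_*K_Y-NK_X$, Lemma \ref{lem-average} shows that $-K_X+\eps h-(1-\eps)D$ is nef. So $-(K_X+D)$ is nef.

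Fix a prime divisor $F$ over $X$, and let $F_j,e_j,d_j$ be as in the proof of Proposition \ref{prop-nc}. Let $\theta=g^*(\bigwedge_i dz_i/z_i)$, where the $z_i$ are affine coordinates on $\PP^n$. Write the pullback of a local generator of $\omega_X$ as $\chi\theta$ with $\chi\in\mathbb C(Y)$. Then $\operatorname{div}(\chi)\ge R_f-R_g$ over the open set in question. Since $\theta$ has at most a simple pole along $F_j$, we have $\ord_{F_j}\chi\le e_ja(F)$. Taking the norm of $\chi$ gives
\[
\ord_F(f_*R_f-f_*R_g)\le Na(F).
\]
By Lemma \ref{lem-average}, it follows that
\[
(1-\eps)\ord_FD\le a(F)+\ord_F\bigl(\tfrac1Nf_*R_g\bigr).
\]
The order of an effective divisor along $F$ is bounded by a fixed multiple of its degree, so the last term tends to $0$. Thus $(X,D)$ is log canonical. By Proposition \ref{prop-logfano}, the nef divisor $-(K_X+D)$ is not ample, and hence it is trivial.

\emph{Step 2: positivity of $\mathcal T=T_X(-\log D)$.} The divisor $D$ has normal crossings on an open set $X_1$ whose complement has codimension $\ge3$. Put $G=(f^*D)_{\mathrm{red}}$. By Lemma \ref{lem-average}, we have $f_*G\le\eps ND$.

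Let $v$ be a section of $T_Y(L)$. By \eqref{eq-local}, $df(v)$ is a rational section of $f^*\mathcal T\otimes\OO(L)$ over $X_1$ with poles bounded by $G$. As in Lemma \ref{lem-average}, its norm is a section of $N\zeta+f_*L+f_*G$ on $\PP(\mathcal T|_{X_1})$, where $\zeta$ is the tautological class. For general $v$, the norm is nonzero at any prescribed point lying over the complement of the branch locus.

Let $C\to X_1$ be a map from a smooth projective curve whose image lies in none of the countably many branch loci. Every quotient line bundle $Q$ of $\mathcal T|_C$ then satisfies $\deg Q\ge-\eps(h+D)\cdot C$ for all $\eps$ in our sequence. So $\mathcal T|_C$ is nef.

\emph{Step 3: conclusion.} Let $S\subseteq X_1$ be a very general complete intersection surface of large multidegree. By Step 2, the bundle $\mathcal T|_S$ is almost nef, that is, nef on all curves outside a countable union of proper subvarieties. Its determinant is trivial. By \cite[Theorem 1.8]{HP19}, an almost nef bundle with trivial determinant on a projective manifold is numerically flat. It is then an iterated extension of unitary flat bundles \cite[Theorem 1.18]{DPS94}. Since $S$ is simply connected, $\mathcal T|_S$ is trivial.

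By the lemma of Enriques--Severi--Zariski, $h^0(X,\Omega^1_X(\log D))=n$. The residue of such a form along $D_i$ is regular in codimension one on the normalization of $D_i$, so it is a constant $c_i$. These constants determine the form and satisfy $\sum c_i[D_i]=0$. So $D$ has at least $n+1$ components. As $D\sim-K_X$, the index of $X$ is at least $n+1$, and $X\cong\PP^n$ by \cite{KO73}. This contradiction proves the first assertion. The degree bound follows by taking top self-intersections.
\end{proof}

\section{Examples, Proof of Corollary \ref{cor}}

For targets which are not Fano, the argument below is that of \cite[Proposition 2.1]{ARV99}, supplemented by a theorem of Lutowski on flat manifolds.

\begin{proof}[Proof of Corollary \ref{cor}]
Put $c=\binom{n+1}2$. By \cite{AS95}, the ample divisor $B=K_Y+(c+1)H_Y$ is globally generated. So $A=K_Y+(n+2)B$ is very ample \cite[Example 1.8.23]{Laz04}. We have
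\[
K_Y+(n+1)A=(n+2)^2K_Y+(n+1)(n+2)(c+1)H_Y,
\]
and $(n+1)(c+1)\le(n+2)c$. For Fano $X$, the stated bound now follows from Theorem \ref{thm-main}. If $K_X$ is ample, then $\deg(f)K_X^n\le K_Y^n$.

Suppose that $K_X\equiv0$, and let $H$ be ample on $X$. By Yau's theorem \cite{Yau78}, either $c_2(X)\cdot H^{n-2}>0$, or $X=T/\Gamma$, where $T$ is an abelian variety and $\Gamma$ is a finite group acting freely and without translations. In the second case $\Gamma\ne1$, since $b_2(X)=1$. By \cite[Theorem 1]{Lut18}, the $\Gamma$-module $H_1(T,\mathbb Q)$ then has at least two isotypic components. Each defines a nonzero proper abelian subvariety $T_1$ preserved by the linear action of $\Gamma$. The fibration $X\to(T/T_1)/\Gamma$ contradicts $b_2(X)=1$. So $c_2(X)\cdot H^{n-2}>0$.

Let $G$ be twice a very ample divisor on $X$ constructed as above. Then $\Omega_X(G)$ is globally generated, and $G\equiv aH$ with $a$ depending only on $n$. Take $n-1$ general sections of $\Omega_X(G)$. The differential $df$ has rank $\ge n-1$ at a general point of every divisor, so the induced sections of $\Omega_Y(f^*G)$ degenerate only in codimension $2$. Their degeneracy scheme contains the preimage of the one on $X$. Hence $c_2(\Omega_Y(f^*G))-f^*c_2(\Omega_X(G))$ is effective. Writing $f^*H\equiv mH_Y$ and intersecting with $H_Y^{n-2}$, we obtain
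\[
m^2\,\frac{c_2(X)\cdot H^{n-2}}{H^n}\,H_Y^n\le c_2(Y)\cdot H_Y^{n-2}+(n-1)am\,K_Y\cdot H_Y^{n-1}.
\]
This bounds $m$, and hence $\deg(f)=m^nH_Y^n/H^n$.
\end{proof}

We close with two examples which limit possible improvements of Theorem \ref{thm-main}.

\begin{example}\label{ex-fermat}
Let $n\ge3$ and $m\ge1$. In $\PP^{n+1}$, take $X=\{\sum x_i^2=0\}$ and $Y=\{\sum y_i^{2m}=0\}$, and let $f$ be given by $x_i=y_i^m$. With $A=\OO_Y(1)$, we have
\[
-f^*K_X=\ell(X)\,mA,\qquad K_Y+(n+1)A=(2m-1)A .
\]
The case $m=1$ shows that $6$ cannot be replaced by a number less than $1$. Even for morphisms of arbitrarily large degree, it cannot be replaced by $\frac12$.
\end{example}

\begin{example}
If $\rho(Y)>1$, the conclusion of Theorem \ref{thm-main} cannot be strengthened to the pseudo-effectivity of $c(K_Y+(n+1)A)+f^*K_X$ for a constant $c$ independent of $f$. Indeed, Oguiso \cite{Ogu15} constructed a smooth quartic surface $S$ without $(-2)$-curves which has an automorphism of positive entropy. Since $S$ contains no line, taking the span of a subscheme of length two defines a finite morphism $S^{[2]}\to\operatorname{Gr}(2,4)$. Composing it with the powers of the induced automorphism of $S^{[2]}$ gives morphisms $f$ onto a quadric fourfold for which the ample classes $-f^*K_X$ are unbounded.
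\end{example}

\end{document}
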